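\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Mlt}{\mathrm{Mlt}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Nuc}{\mathrm{Nuc}}
\newcommand{\ld}{\backslash}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{A Bruck--Slaby theorem for automorphic loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove that every automorphic loop, finite or infinite, is locally centrally nilpotent modulo its middle nucleus, and that the class of a $d$-generated subloop of this quotient is bounded in terms of $d$ alone. It follows that simple automorphic loops of every cardinality are groups. Using Greer's correspondence between Bruck loops and $\Gamma$-loops, we then solve a Burnside problem: a finitely generated commutative automorphic loop whose elements have odd order is finite. Finally, we prove Greer's conjecture that the $\Gamma$-loop of a uniquely $2$-divisible metabelian group is automorphic.
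\end{abstract}

\subjclass[2020]{20N05}
\keywords{automorphic loops, middle nucleus, Bruck--Slaby theorem, simple loops, Burnside problem, $\Gamma$-loops}
\maketitle

\section{Introduction}
\label{sec:intro}
A loop is a set $Q$ with a binary operation and a neutral element $1$ such that all translations $L_x:y\mapsto xy$ and $R_x:y\mapsto yx$ are bijections. The translations generate the multiplication group $\Mlt(Q)$, in which the stabilizer of $1$ is the inner mapping group $\Inn(Q)$. The loop is \emph{automorphic} if $\Inn(Q)\leq\Aut(Q)$. For general loop theory we refer to \cite{bruck,hala}, and for a survey of automorphic loops to \cite{lectures}.

Automorphic loops were introduced by Bruck and Paige \cite{BP}. The two classical families of examples are groups and commutative Moufang loops. The central result on the second family is the Bruck--Slaby Theorem: a commutative Moufang loop on $d\geq 2$ generators is centrally nilpotent of class at most $d-1$. An extension of this theorem to all automorphic loops has to leave room for arbitrary groups. We show that all the room needed is in the \emph{middle nucleus}
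\[
N_\mu(Q)=\{n\in Q\mid (xn)y=x(ny)\text{ for all }x,y\in Q\},
\]
which is a group and a normal subloop. Our main result (Theorem \ref{main}) is the following.

\smallskip
\emph{There is a function $c$ such that, for every automorphic loop $Q$, each $d$-generated subloop of $Q/N_\mu(Q)$ is centrally nilpotent of class at most $c(d)$.}
\smallskip

The published structure theory deals mostly with finite loops. Jedli\v{c}ka, Kinyon and Vojt\v{e}chovsk\'{y} proved the Odd Order, Lagrange and Cauchy Theorems for commutative automorphic loops \cite{JKV1}, and the central nilpotence of those of odd prime power order \cite{JKV3}. Greer \cite{greer} added the Sylow and Hall Theorems. He placed commutative automorphic loops in the larger variety of $\Gamma$-loops, and showed that the categories of $\Gamma$-loops and of Bruck loops of odd order are isomorphic. Grishkov, Kinyon and Nagy \cite{GKN} proved that finite commutative automorphic loops are solvable, and Kinyon, Kunen, Phillips and Vojt\v{e}chovsk\'{y} \cite{KKPV} did the same for automorphic loops of odd order. Behind much of this work is the question, posed for finite loops in \cite{JKNV,KKPV}, whether a simple automorphic loop must be a group.

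The main theorem answers this question with no restriction on the cardinality (Theorem \ref{simple}). Its proof uses neither the Feit--Thompson Theorem nor the classification of finite simple groups. Apart from basic identities, we quote three results: the Bruck--Slaby Theorem itself, the theorem of Kinyon, Kunen and Phillips \cite{KKP} that diassociative automorphic loops are Moufang, and Heineken's theorem \cite{heineken} that $3$-Engel groups are locally nilpotent. The proof gives no explicit formula for $c(d)$.

Because finiteness is not assumed, it can be a conclusion. We show that a finitely generated commutative automorphic loop whose elements have odd order is finite (Theorem \ref{burnside}). Examples of Grishkov, Rasskazova and Vojt\v{e}chovsk\'{y} \cite{GRV} show that neither ``commutative'' nor ``odd'' can be omitted.

Several of our tools have precedents. Passing from generators to subloops by means of fixed points of inner mappings is the method of \cite{BP}. The computation in {\S}\ref{sec:three} proves a variant of Osborn's theorem \cite{osborn} that commutative diassociative automorphic loops are Moufang. The statements in {\S}\ref{sec:relation} were suggested by calculations in the Lie triple systems that Grishkov and P\'erez-Izquierdo \cite{GPI} attach to commutative automorphic formal loops. Commutative automorphic loops that are associative modulo the middle nucleus were studied by Nagy \cite{nagy}.

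The paper is arranged as follows. In {\S}\ref{sec:auto} we fix notation and introduce a ternary operation preserved by $\Mlt(Q)$. In {\S}\ref{sec:relation} we use it to produce elements that associate in the middle position with larger and larger subloops. In {\S}\ref{sec:three} we show that a $3$-generated automorphic loop is commutative Moufang modulo its middle nucleus (Theorem \ref{threegen}). In {\S}\ref{sec:nontrivial} we prove that a nontrivial finitely generated automorphic loop has nontrivial middle nucleus (Theorem \ref{nontrivial}), and in {\S}\ref{sec:main} we deduce the main theorem. In {\S}\ref{sec:gamma} we treat the Burnside problem and answer two questions from \cite{greer}. Some open problems are listed in {\S}\ref{sec:end}.

\section{Automorphic loops}
\label{sec:auto}
Until the end of {\S}\ref{sec:main}, all loops are automorphic. They form a variety. Maps act on the right, juxtaposition binds more tightly than $\cdot$, and $x\ld y=yL_x^{-1}$, $y/x=yR_x^{-1}$. For a subloop $P$ of $Q$, put $\Mlt_Q(P)=\gen{L_x,R_x\mid x\in P}\leq\Mlt(Q)$, and let $\Inn_Q(P)$ be the stabilizer of $1$ in this group.

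For elements or subsets $S_1,S_2,S_3$ of $Q$, we write $(S_1,S_2,S_3)=1$ if $s_1s_2\cdot s_3=s_1\cdot s_2s_3$ for all $s_i\in S_i$. The \emph{nucleus} $\Nuc(Q)$ consists of the $n$ with $(n,Q,Q)=(Q,n,Q)=(Q,Q,n)=1$. The \emph{center} $Z(Q)$ consists of the nuclear elements that commute with all of $Q$. We denote by $A(Q)$ and $Q'$ the smallest normal subloops whose quotients are a group and an abelian group, respectively. A subloop is normal if and only if it is invariant under $\Inn(Q)$. Hence a characteristic subloop of a normal subloop is normal.

\begin{theorem}[\cite{BP,JKNV,KKP}]
\label{known}
Let $Q$ be an automorphic loop.
\begin{itemize}
\item[(i)] $Q$ is power-associative and flexible, that is, $xy\cdot x=x\cdot yx$.
\item[(ii)] $(xy)^{-1}=y^{-1}x^{-1}$ for all $x,y\in Q$.
\item[(iii)] If $x^{-1}\cdot xy=y$ for all $x,y\in Q$, then $Q$ is Moufang and $Q/\Nuc(Q)$ is commutative.
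\end{itemize}
\end{theorem}
Parts (i), (ii) and the first claim of (iii) are collected in Lecture 1 of \cite{lectures}. The last claim is in \cite[Corollary 2]{KKP}.

\begin{theorem}[Bruck--Slaby, {\cite[Theorem VIII.10.1]{bruck}}]
\label{BS}
A commutative Moufang loop generated by $d\geq 2$ elements is centrally nilpotent of class at most $d-1$.
\end{theorem}

We use the inner mappings
\begin{gather*}
T_x=R_xL_x^{-1},\qquad C_x=L_xL_{x^{-1}},\\
\lambda(x,y)=L_yL_xL_{xy}^{-1},\qquad \rho(x,y)=R_xR_yR_{xy}^{-1},\qquad \mu(x,y)=R_yL_xR_y^{-1}L_x^{-1}.
\end{gather*}
The maps $T_x$, $\lambda(x,y)$ and $\rho(x,y)$ generate $\Inn(Q)$ \cite{bruck}. By flexibility, $\lambda(x,y)$ fixes $x$. The inversion map $J$ commutes with all automorphisms and satisfies $JR_xJ=L_{x^{-1}}$, so
\begin{equation}
\label{rholambda}
\rho(x,y)=\lambda(y^{-1},x^{-1}).
\end{equation}

Two observations will be used without reference.
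\begin{itemize}
\item The fixed points of an automorphism form a subloop. Hence if two elements of $\Mlt(Q)$ agree at $1$, the set on which they agree is a subloop.
\item If $\alpha\in\Aut(Q)$, then $\alpha^{-1}L_x\alpha=L_{x\alpha}$ and $\alpha^{-1}R_x\alpha=R_{x\alpha}$. Hence an automorphism that fixes a subloop $P$ pointwise centralizes $\Mlt_Q(P)$.
\end{itemize}

\begin{lemma}
\label{closed}
If $(S_1,S_2,S_3)=1$, then $(\gen{S_1},\gen{S_2},\gen{S_3})=1$ and $(S_3,S_2,S_1)=1$. Moreover, if $Q=\gen{X}$, then
\begin{itemize}
\item[(i)] $n\in N_\mu(Q)$ if and only if $n$ is fixed by $\mu(x,y)$ for all $x,y\in X$,
\item[(ii)] $n\in Z(Q)$ if and only if $n$ is fixed by $\mu(x,y)$, $\lambda(x,y)$ and $T_x$ for all $x,y\in X$.
\end{itemize}
\end{lemma}
\begin{proof}
The equation $xy\cdot z=x\cdot yz$ is equivalent to each of the statements that $\rho(y,z)$ fixes $x$, that $\mu(x,z)$ fixes $y$, and that $\lambda(x,y)$ fixes $z$. So we may replace the $S_i$ by $\gen{S_i}$ one at a time. Taking inverses then gives $(S_3,S_2,S_1)=1$. Parts (i) and (ii) follow, since the elements that commute with $n$ are the fixed points of $T_n$.
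\end{proof}

Now define
\[
m(x,e,y)=e^{-1}\ld(e^{-1}x\cdot e^{-1}y).
\]
This is the product of $x$ and $y$ after the neutral element has been moved to $e$. In a group it equals $xe^{-1}y$.

\begin{lemma}\
\label{ternary}
\begin{itemize}
\item[(i)] $m(x,1,y)=xy$, $m(1,e,y)=e^{-1}y$ and $m(x,e,1)=xe^{-1}$.
\item[(ii)] $m(xg,eg,yg)=m(x,e,y)g$ for all $g\in\Mlt(Q)$.
\item[(iii)] The maps $x\mapsto m(x,e,y)$, $y\mapsto m(x,e,y)$ and $e\mapsto m(x,e^{-1},y)$ belong to $\Mlt(Q)$. The last of them is $R_{x^{-1}}^{-1}R_{x\ld y}L_x$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from the definition and flexibility. If $h\in\Mlt(Q)$ and $eh=1$, then $h^{-1}L_{e^{-1}}$ is an automorphism, so $m(x,e,y)=(xh\cdot yh)h^{-1}$. Applying this also to the point $eg$ and the map $g^{-1}h$ gives (ii). The first two claims of (iii) are clear. For the third, (i), (ii) and Theorem \ref{known}(ii) give
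\[
m(x,e^{-1},y)=x\cdot m(1,x\ld e^{-1},x\ld y)=x\cdot (x\ld e^{-1})^{-1}(x\ld y)=x\cdot(e/x^{-1})(x\ld y).\qedhere
\]
\end{proof}

For a subloop $P$, the set of all $n\in Q$ with $(P,n,P)=1$ is invariant under $\Inn_Q(P)$. On this set the inner mappings satisfy extra relations.

\begin{lemma}
\label{onC}
Let $P\leq Q$, let $x,y\in P$ and suppose that $(P,n,P)=1$. Then
\begin{itemize}
\item[(i)] $n\lambda(x,y)=n\lambda(y,xT_y)$,
\item[(ii)] $nT_xT_y\lambda(x,y)=n\rho(x,y)T_{xy}$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $x'=xT_y$ and $n'=nT_y^{-1}$, so that $yx'=xy$ and $n'y=yn$. Then
\[
y\cdot x'n=m(x',1,n)L_y=m(xy,y,n'y)=m(x,1,n')R_y=xn'\cdot y=x\cdot n'y=x\cdot yn,
\]
which is (i). For (ii), we have $nx\cdot y=(x\cdot nT_x)y=x(nT_x\cdot y)=x(y\cdot nT_xT_y)$. Now divide on the left by $xy$.
\end{proof}

\begin{lemma}
\label{onN}
Let $N=N_\mu(Q)$.
\begin{itemize}
\item[(i)] The restrictions of $\lambda(x,y)$ and $\rho(x,y)$ to $N$ depend only on $xN$ and $yN$.
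\item[(ii)] If $k\in N$, then $T_{xk}$ and $T_xT_k$ agree on $N$.
\item[(iii)] Let $V\leq N$ be abelian and normal in $Q$. An inner mapping that acts trivially on $Q/V$ commutes on $V$ with every inner mapping.
\end{itemize}
\end{lemma}
\begin{proof}
Let $k,n\in N$ and $\lambda=\lambda(x,y)$. Then
\[
x(yk\cdot n)=x(y\cdot kn)=(xy)(k\lambda\cdot n\lambda)=(xy\cdot k\lambda)(n\lambda)=(x\cdot yk)(n\lambda),
\]
so $n\lambda(x,yk)=n\lambda$. Now (i) follows from Lemma \ref{onC}(i) and \eqref{rholambda}. In particular $\lambda(x,k)$ and $\rho(x,k)$ are trivial on $N$, so (ii) follows from Lemma \ref{onC}(ii). By (i) and (ii), the restrictions to $V$ of $T_x$, $\lambda(x,y)$ and $\rho(x,y)$ depend only on $xV$ and $yV$. They are therefore unchanged under conjugation by an inner mapping that is trivial on $Q/V$.
\end{proof}

\section{Associating in the middle}
\label{sec:relation}
For $z\in Q$ and $\alpha\in\Aut(Q)$, write $[z,\alpha]=z\ld(z\alpha)$. The result of applying $z\mapsto[z,\alpha]$ a total of $k$ times is denoted by $[z,{}_k\,\alpha]$.

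\begin{definition}
For an element or subset $S$ of $Q$, put $K(S)=\{n\in Q\mid (S,n,Q)=1\}$. For $u,v\in Q$, write $u\sim_S v$ if $\lambda(x,u)=\lambda(x,v)$ for all $x\in S$.
\end{definition}

Thus $\sim_S$ is an equivalence relation, $K(S)$ is the class of $1$, and $K(Q)=N_\mu(Q)$. We have $K(S)\alpha=K(S\alpha)$ for $\alpha\in\Aut(Q)$. By Lemma \ref{closed}, $K(S)$ is a subloop and equals $K(\gen{S})$. The same lemma and flexibility show that one further generator comes for free:
\begin{equation}
\label{onemore}
\text{if $n\in K(S)$, $z\in Q$ and $P=\gen{S,z}$, then $(P,n,P)=1$.}
\end{equation}

\begin{lemma}
\label{sim}
Let $u,v,w\in Q$.
\begin{itemize}
\item[(i)] The set $\{x\in Q\mid u\sim_x v\}$ is a subloop.
\item[(ii)] If $S\leq Q$, then $\Mlt_Q(S)$ preserves the relation $\sim_S$. In particular, for $u\in S$ we have $u\sim_S v$ if and only if $u\ld v\in K(S)$.
\item[(iii)] If $u\sim_u v$ and $wu\sim_{wu}wv$, then $wu\sim_w wv$.
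\end{itemize}
\end{lemma}
\begin{proof}
Let $\tau(u,e)$ be the map $z\mapsto m(u,e,z)$. Then
\begin{equation}
\label{tau}
\tau(u,e)=L_{e^{-1}}L_{e^{-1}u}L_{e^{-1}}^{-1}=L_{e^{-1}}\lambda(e^{-1},u)^{-1}L_u .
\end{equation}
Hence $u\sim_x v$ if and only if $u\ld m(u,x^{-1},z)=v\ld m(v,x^{-1},z)$ for all $z$. For fixed $z$, both sides are functions of $x$ that lie in $\Mlt(Q)$ and send $1$ to $z$, by Lemma \ref{ternary}. This proves (i).

Put $\Psi_{u,v}(e)=\tau(u,e)^{-1}\tau(v,e)=L_u^{-1}\lambda(e^{-1},u)\lambda(e^{-1},v)^{-1}L_v$. By (i), the relations $\sim_e$ and $\sim_{e^{-1}}$ coincide, so $u\sim_e v$ if and only if $\Psi_{u,v}(e)=\Psi_{u,v}(1)$. By Lemma \ref{ternary}(ii),
\[
\Psi_{ug,vg}(eg)=g^{-1}\Psi_{u,v}(e)g\qquad\text{for all }g\in\Mlt(Q).
\]
For a subloop $S$, the relation $u\sim_S v$ says that $\Psi_{u,v}$ is constant on $S$. Since $Sg=S$ for $g\in\Mlt_Q(S)$, we get the first claim of (ii). The second is the case $g=L_u^{\pm1}$. In (iii), take $g=L_w$. The first hypothesis gives $\Psi_{wu,wv}(w)=\Psi_{wu,wv}(wu)$, and by the second this equals $\Psi_{wu,wv}(1)$.
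\end{proof}

Part (i) will be used constantly: to prove that $u\sim_P v$, it is enough to check a set of generators of $P$. The individual checks come from the next lemma.

\begin{lemma}
\label{key}
If $\alpha\in\Aut(Q)$ fixes $x$ and commutes with $\lambda(x,u)$, then $u\sim_x u\alpha$. In particular,
\begin{itemize}
\item[(i)] $u\sim_x uC_x$ and $u\sim_x uT_x$ for all $u,x\in Q$,
\item[(ii)] if $P\leq Q$, $(P,n,P)=1$ and $\alpha\in\Inn_Q(P)$ fixes $x\in P$, then $n\sim_x n\alpha$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\lambda(x,u\alpha)=\alpha^{-1}\lambda(x,u)\alpha=\lambda(x,u)$. For (i), note that $\lambda(x,u)$ fixes $\gen{x}$ pointwise. For (ii), note that $\lambda(x,n)$ fixes $P$ pointwise.
\end{proof}

\begin{proposition}
\label{twogen}
If $P=\gen{x,u}\leq Q$, then $P'\leq K(P)$. In particular, $u\sim_P uC_x$ and $u\sim_P uT_x$.
\end{proposition}
\begin{proof}
Put $y=ux$ and $\alpha=C_y\lambda(y^{-1},u)^{-1}$. Both factors of $\alpha$ fix $y^{-1}$ and commute with $\lambda(y^{-1},u)$, so $u\sim_{y^{-1}}u\alpha$ by Lemma \ref{key}. By \eqref{tau}, $\alpha=L_y\tau(u,y)L_u^{-1}$. Using flexibility and Lemma \ref{ternary},
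\[
u\alpha=u\ld m(u,ux,u\cdot xu)=m(1,x,xu)=x^{-1}\cdot xu=uC_x .
\]
We also have $u\sim_x uC_x$, and $x$ and $y^{-1}$ generate $P$. Hence $u\sim_P uC_x$, and $[u,C_x]\in K(P)$ by Lemma \ref{sim}(ii). By symmetry, $[x,C_u]\in K(P)$.

The subloop $K=P\cap K(P)$ is invariant under $\Inn_Q(P)$, so it is normal in $P$. In $P/K$ we have $(x^{-1},x,u)=(u^{-1},u,x)=1$. By Lemma \ref{closed} and flexibility, all triples of generators associate in $P/K$, and so $P/K$ is a group. In this group, conjugation by $x$ and by $ux$ have the same effect on $u$. Hence $uT_x\sim_P uT_y$ by Lemma \ref{sim}(ii). Since $u\sim_y uT_y$, we get $u\sim_y uT_x$. Also $u\sim_x uT_x$, so $u\sim_P uT_x$. Thus $[u,T_x]\in K$ and $P/K$ is abelian.
\end{proof}

\begin{lemma}
\label{relative}
Let $P\leq Q$ and suppose that $(P,n,P)=1$. Let $x,y\in P$ and $S=\gen{x,y}$. Then
\begin{itemize}
\item[(i)] $n\sim_S n\lambda(x,y)$ and $n\sim_S n\rho(x,y)$,
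\item[(ii)] $nT_{xy}\sim_S nT_xT_y$,
\item[(iii)] $[n,C_x]\in K(P)$.
\end{itemize}
\end{lemma}
\begin{proof}
The map $\lambda(x,y)$ fixes $x$, the map $\lambda(y,xT_y)$ fixes $y$, and they agree at $n$ by Lemma \ref{onC}(i). So (i) follows from Lemma \ref{key}(ii) and \eqref{rholambda}. It applies equally to all images of $n$ under $\Inn_Q(P)$. By (i) and Lemmas \ref{onC}(ii) and \ref{sim}(ii),
\[
nT_xT_y\sim_S nT_xT_y\lambda(x,y)=n\rho(x,y)T_{xy}\sim_S nT_{xy},
\]
which is (ii). For (iii), we have
\[
\lambda(x,y)\lambda(x^{-1},xy)=L_yC_xL_{yC_x}^{-1}=C_x .
\]
As $\gen{x^{-1},xy}=S$, two applications of (i) give $n\sim_y nC_x$. This holds for all $y\in P$, and $n\sim_n nC_x$ by Proposition \ref{twogen}. Hence $n\sim_{\gen{P,n}}nC_x$, and Lemma \ref{sim}(ii) applies.
\end{proof}

\begin{proposition}
\label{grow}
Let $S\subseteq Q$, $n\in K(S)$ and $x\in Q$.
\begin{itemize}
\item[(i)] $[n,C_x]\in K(S\cup\{x\})$.
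\item[(ii)] If $x\in S$, then $[n,C_x]\in N_\mu(Q)$.
\item[(iii)] If $wC_x=w$, then $[u,C_x]\in K(w)$ for all $u\in Q$.
\end{itemize}
\end{proposition}
\begin{proof}
By \eqref{onemore}, Lemma \ref{relative}(iii) applies to $P=\gen{S,z}$ whenever $x\in P$. Taking $z=x$ gives (i), and letting $z$ range over $Q$ gives (ii). For (iii), write $u=wv$, so that $uC_x=w\cdot vC_x$. By Proposition \ref{twogen}, $v\sim_v vC_x$ and $u\sim_u uC_x$. Lemma \ref{sim}(iii) gives $u\sim_w uC_x$. Hence $u\sim_{\gen{u,w}}uC_x$, and Lemma \ref{sim}(ii) applies.
\end{proof}

We also need analogs of Proposition \ref{grow}(ii) for $T_x$ and $\lambda(x,y)$.

\begin{lemma}
\label{Tnil}
If $n\in K(x)$, then $[n,{}_2\,T_x]\in N_\mu(Q)$.
\end{lemma}
\begin{proof}
Put $n_1=[n,T_x]$. Fix $u\in Q$ and let $P=\gen{x,u}$. By \eqref{onemore}, Lemma \ref{relative} applies to $P$ and any element of $K(x)$.

Write $xT_u^{-1}=xk$. Then $k\in P'\leq K(x)$ by Proposition \ref{twogen}. The elements $nT_x$ and $nT_xT_k$ both lie in the subloop $K(x)$, so $nT_x\sim_x nT_xT_k$. Also $nT_x\sim_k nT_xT_k$ by Lemma \ref{key}(i). Using Lemmas \ref{key}(i) and \ref{relative}(ii) for the first two steps, we obtain
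\[
n\sim_{xk}nT_{xk}\sim_{xk}nT_xT_k\sim_{xk}nT_x .
\]
By Proposition \ref{twogen}, $n\sim_{\gen{x,n}}nT_x$ as well. Lemma \ref{sim}(ii) now shows that $n_1$ lies in both $K(x)$ and $K(xT_u^{-1})$.

Thus $n_1$ and $n_1T_u$ lie in $K(x)$, so $n_1\sim_x n_1T_u$. Since $n_1\sim_u n_1T_u$, we have $n_1\sim_P n_1T_u$. Applying $T_x$ gives
\[
n_1T_x\sim_P n_1T_uT_x\sim_P n_1T_{ux}\sim_{ux}n_1 .
\]
Together with $n_1T_x\sim_x n_1$, this yields $n_1T_x\sim_u n_1$. As $u$ was arbitrary, $[n_1,T_x]\in K(Q)$ by Lemma \ref{sim}(ii).
\end{proof}

\begin{lemma}
\label{lambdanil}
If $n\in K(\{x,y\})$, then $[n,\lambda(x,y)]\in N_\mu(Q)$.
\end{lemma}
\begin{proof}
Let $S=\{s\in Q\mid (s,n,Q)=1\}$. This is a subloop containing $x$ and $y$, and it is invariant under all automorphisms that fix $n$. Let $z\in Q$ and $s\in S$. By Lemma \ref{closed}, $\mu(z,s)$ fixes $n$, so
\[
(zS)s=z(Ss)=zS .
\]
It follows that $wS\subseteq zS$ whenever $w\in zS$. Replacing $z$ by $zs$ in the display gives $zs\in((zs)S)s$, that is, $z\in(zs)S$. Hence $(zs)S=zS=z(sS)$, which says that $S\lambda(z,s)=S$.

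Therefore $\lambda(z,s)$ preserves $K(S)$. By \eqref{onemore} and Lemma \ref{key}(ii),
\begin{equation}
\label{zs}
v\sim_{\gen{S,z}}v\lambda(z,s)\qquad\text{for all }v\in K(S),\ z\in Q,\ s\in S.
\end{equation}
Now put $y'=y\lambda(z,x)\in S$. Then
\[
\lambda(x,y)\lambda(z,xy)=L_yL_xL_zL_{z\cdot xy}^{-1}=\lambda(z,x)\lambda(zx,y').
\]
All four factors preserve $K(S)$, and $\gen{S,zx}=\gen{S,z}$. Three applications of \eqref{zs} give $n\lambda(x,y)\sim_z n$. As $z$ was arbitrary, Lemma \ref{sim}(ii) finishes the proof.
\end{proof}

\section{Loops with three generators}
\label{sec:three}
By Proposition \ref{twogen}, a $2$-generated automorphic loop is an abelian group modulo its middle nucleus. We now allow a third generator.

\begin{theorem}
\label{threegen}
If $Q$ is generated by three elements, then $Q/N_\mu(Q)$ is a commutative Moufang loop.
\end{theorem}
\begin{proof}
We work in $\bar Q=Q/N_\mu(Q)$. Call a triple \emph{basic} if it is the image of a generating triple of $Q$. A basic triple stays basic if we permute its entries, invert an entry, or multiply one entry by another.

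If $Q=\gen{a,b,z}$, then $\gen{a,b}'\leq K(\{a,b\})\leq N_\mu(Q)$ by Proposition \ref{twogen} and \eqref{onemore}. So any two entries of a basic triple generate an abelian group. For an entry $x$, the maps $T_x$ and $C_x$ then fix all three entries and are trivial. It follows that $L_{x^{-1}}=L_x^{-1}$. It also follows that every $T_q$ fixes a set of generators, so $\bar Q$ is commutative. By \eqref{rholambda}, $\lambda(p,q)=\lambda(p^{-1},q^{-1})$ for all $p,q\in\bar Q$.

Fix a basic triple $(x,a,b)$ and put $c=(ab)^{-1}$. The roles of $a,b,c$ are symmetric: $x$ forms a basic triple with any two of them, and the product of those two is the inverse of the third. For $t\in\{a,b,c\}$, let
\[
\alpha_t=\lambda(x,t)=L_t^{-1}L_x^{-1}L_{xt},\qquad \beta_t=\lambda(x^{-1},t)=L_t^{-1}L_xL_{x^{-1}t}.
\]
These automorphisms fix $\gen{x,t}$ pointwise, so they commute with the translations by its elements. Thus
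\begin{equation}
\label{LL}
\begin{aligned}
L_tL_x&=\alpha_tL_{xt}, & L_xL_t&=\alpha_t^{-1}L_{xt},\\
L_tL_x^{-1}&=\beta_tL_{x^{-1}t},\qquad & L_x^{-1}L_t&=\beta_t^{-1}L_{x^{-1}t}.
\end{aligned}
\end{equation}
The first row gives $L_tL_x=\alpha_t^2L_xL_t$ and the second gives $L_xL_t=\beta_t^2L_tL_x$. Hence $\beta_t^2=\alpha_t^{-2}$. Next,
\begin{gather*}
(ab)\alpha_a=xa\cdot x^{-1}b=(ab)\beta_b,\\
(ab)\alpha_a^{-2}=bL_xL_aL_x^{-1}=aL_{xb}L_x^{-1}=(ab)\alpha_b^{-1}.
\end{gather*}
So $c\alpha_a=c\beta_b$ and $c\alpha_a^{-2}=c\alpha_b^{-1}$, and likewise after any permutation of $a,b,c$. The automorphism $\beta_b\alpha_a^{-1}$ therefore fixes $x$ and $c$, and sends $b$ to $b\alpha_a^{-1}=b\alpha_c^{-2}$. It agrees with $\alpha_c^{-2}$ on a set of generators, so $\beta_b=\alpha_c^{-2}\alpha_a$. By symmetry,
\[
\beta_a=\alpha_b^{-2}\alpha_c=\alpha_c^{-2}\alpha_b,\qquad \beta_c=\alpha_a^{-2}\alpha_b=\alpha_b^{-2}\alpha_a .
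\]
Multiplying the two expressions for $\beta_a$ gives $\alpha_a^{-2}=\alpha_b^{-2}\alpha_c^{-1}\alpha_b$. The two expressions for $\beta_c$ give $\alpha_b^2\alpha_a^{-2}=\alpha_a\alpha_b^{-1}$. Hence
\[
\alpha_c^{-1}=\alpha_b^2\alpha_a^{-2}\alpha_b^{-1}=\alpha_a\alpha_b^{-2},
\]
that is, $\alpha_a\beta_a=1$. By \eqref{LL},
\[
L_xL_{x^{-1}a}L_x=\beta_aL_aL_x=\beta_a\alpha_aL_{xa}=L_{xa}.
\]

By Lemma \ref{ternary}(iii), we have shown that
\begin{equation}
\label{moufang}
m(p,q^{-1},r)=pr\cdot q\qquad\text{for all }q\in\bar Q
\end{equation}
whenever $p$ and $r$ are two of the entries of a basic triple. If $p=r$ is a single entry, then \eqref{moufang} says that $L_p^2=L_{p^2}$, which follows from $C_p=1$ and Lemma \ref{closed}. As functions of $p$, the two sides of \eqref{moufang} lie in $\Mlt(\bar Q)$ and agree at $1$. The same is true for $r$. So \eqref{moufang} holds for all $p,r\in\bar Q$. It reads $qp\cdot rq=q(pr\cdot q)$, which is a Moufang identity.
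\end{proof}

\begin{corollary}
\label{engel}
For every automorphic loop $Q$ and all $x,y,z\in Q$,
\[
[z,{}_3\,\mu(x,y)]=1,\qquad [z,{}_3\,T_x]\in N_\mu(Q),\qquad [z,{}_4\,\lambda(x,y)]\in N_\mu(Q).
\]
\end{corollary}
\begin{proof}
Since $[z,T_x]\in K(x)$ by Proposition \ref{twogen}, the second claim follows from Lemma \ref{Tnil}. Let $P=\gen{x,y,z}$. By Theorems \ref{threegen} and \ref{BS}, $P/N_\mu(P)$ has class at most $2$. So $[z,{}_2\,\alpha]\in N_\mu(P)$ for all $\alpha\in\Inn_Q(P)$, which gives the first claim.

Now let $\alpha=\lambda(x,y)$ and $n=[z,{}_2\,\alpha]$. Lemma \ref{onN}(i), applied in $P$, gives $n\alpha=n\lambda(xn,y)$. By Lemma \ref{relative}(i), $n\sim_S n\alpha$ for $S=\gen{x,y,xn}$. Since $n\in S$, we have $[n,\alpha]\in K(S)$, and Lemma \ref{lambdanil} gives the third claim.
\end{proof}

\section{The middle nucleus is nontrivial}
\label{sec:nontrivial}
Call an automorphism $\alpha$ of a loop $V$ \emph{unipotent} if for each $v\in V$ there is a $k$ with $[v,{}_k\,\alpha]=1$. Such an $\alpha$ fixes a nontrivial element of every nontrivial invariant subloop, namely the last nontrivial term of one of these sequences. The next lemma is proved by a standard argument on nilpotent groups.

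\begin{lemma}
\label{fixed}
Let $G$ be a nilpotent group of automorphisms of a loop $V\neq 1$, generated by finitely many unipotent elements. Then $G$ fixes a nontrivial element of $V$.
\end{lemma}
\begin{proof}
Let $D$ be the set of conjugates of the generators. The subgroups of $G$ satisfy the maximal condition. Choose $F$ maximal among the subgroups that are generated by a subset of $D$ and fix a nontrivial element. Suppose that $F\neq G$, and take a series $F=F_0\unlhd F_1\unlhd\dots\unlhd F_r=G$. Let $i$ be largest with $F_i\cap D\subseteq F$, and choose $\delta\in F_{i+1}\cap D$ outside $F$. Then $\delta$ normalizes $\gen{F_i\cap D}=F$, so it preserves the fixed subloop of $F$. Being unipotent, it fixes a nontrivial element there. This contradicts the choice of $F$.
\end{proof}

\begin{lemma}\
\label{nilinn}
\begin{itemize}
\item[(i)] If $Q$ is centrally nilpotent, then $\Inn(Q)$ is nilpotent.
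\item[(ii)] If $Q/\Nuc(Q)$ is centrally nilpotent, then $M(Q)=\gen{\mu(x,y)\mid x,y\in Q}$ is nilpotent.
\end{itemize}
\end{lemma}
\begin{proof}
The maps $T_x$, $\lambda(x,y)$ and $\rho(x,y)$ depend only on the cosets of $x$ and $y$ modulo $Z(Q)$. So the kernel of $\Inn(Q)\to\Inn(Q/Z(Q))$ is central, and (i) follows by induction on the class. Let $a,b\in\Nuc(Q)$. Then $L_{ax}=L_xL_a$ and $R_{yb}=R_yR_b$, where $L_a$ commutes with all right translations and $R_b$ with all left translations. Hence $\mu(ax,yb)=\mu(x,y)$. So the kernel of $M(Q)\to\Inn(Q/\Nuc(Q))$ is central in $M(Q)$, and (ii) follows from (i).
\end{proof}

\begin{lemma}
\label{descend}
Let $P\leq Q$ and $H=\Inn_Q(P)$, and put
\[
U=\gen{[u,C_x]\mid u,x\in P},\qquad W=\{w\in Q\mid wC_x=w\text{ for all }x\in P\}.
\]
Then $U$ is normal in $P$ and $W$ is an $H$-invariant subloop. An element of $H$ that acts trivially on $P/U$ commutes on $W$ with every element of $H$.
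\end{lemma}
\begin{proof}
The subloop $U$ is characteristic in $P$, and $H$ permutes the maps $C_x$, $x\in P$, by conjugation. This gives the first sentence. By Proposition \ref{grow}(iii) and Lemma \ref{closed},
\begin{equation}
\label{WU}
(W,U,Q)=(Q,U,W)=1 .
\end{equation}
Let $G=\Mlt_Q(P)$, and let $F$ be the subgroup of all $g\in G$ such that
\[
yg\in yU\quad\text{and}\quad (yw)g=(yg)w\qquad\text{for all }y\in P,\ w\in W.
\]

We claim that $F$ is normal in $G$. For $k\in U$ and $w\in W$, we have $m(yk,y,yw)=y\cdot kw=yk\cdot w$ by \eqref{WU}. So $g\in F$ if and only if
\[
yg\in yU\quad\text{and}\quad zg=m(yg,y,z)\qquad\text{for all }y\in P,\ z\in yW.
\]
Every $f\in G$ preserves $m$. For $y\in P$ it also satisfies $(yU)f=(yf)U$ and $(yW)f=(yf)W$, because $L_yfL_{yf}^{-1}\in H$. So the second description of $F$ is invariant under conjugation by $f$, and the claim follows.

An element of $H$ lies in $F$ if and only if it is trivial on both $P/U$ and $W$. By \eqref{WU}, $F$ therefore contains $C_x$, $\lambda(y,k)$ and $\rho(k,y)$ for all $x,y\in P$ and $k\in U$. Modulo $F$, we obtain
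\begin{equation}
\label{modF}
L_{yk}\equiv L_kL_y,\qquad R_{ky}\equiv R_kR_y,\qquad L_{yC_x}\equiv L_y,\qquad R_{yC_x}\equiv R_y .
\end{equation}
Thus $k\mapsto L_kF$ is an antihomomorphism $U\to G/F$ that kills the generators $y\ld(yC_x)$. Similarly, $k\mapsto R_kF$ is a homomorphism that kills the elements $(yC_x)/y$ of $U$. These elements also generate $U$, since they generate a characteristic subloop of $P$ modulo which each $C_x$ is trivial. So $L_k,R_k\in F$ for all $k\in U$. By \eqref{modF}, the cosets $L_yF$ and $R_yF$ depend only on $yU$.

If $h\in H$ is trivial on $P/U$, it follows that $hF$ is central in $G/F$. The commutator of $h$ with any element of $H$ then lies in $F\cap H$, which acts trivially on $W$.
\end{proof}

\begin{theorem}
\label{nontrivial}
A nontrivial finitely generated automorphic loop has nontrivial middle nucleus.
\end{theorem}
\begin{proof}
Let $P=\gen{X}\neq 1$ with $X$ finite, and suppose that $N_\mu(P)=1$.

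Let $B$ be a finite subset of $P$. Working in $P$, choose $S\subseteq B$ maximal with $K(S)\neq 1$. This is possible because $K(\emptyset)=P$. By Proposition \ref{grow}(i) and (ii), every $n\in K(S)$ satisfies $[n,C_b]=1$ for all $b\in B$. So any finitely many of the maps $C_b$ have a common nontrivial fixed point. Since $P$ is countable, there is a sequence $(n_i)$ of nontrivial elements of $P$ such that each $C_b$, $b\in P$, fixes all but finitely many of its terms.

Let $Q$ be the quotient of $P^{\mathbb N}$ by the normal subloop of sequences that are eventually $1$. This is an automorphic loop, and we identify $P$ with the classes of constant sequences. Define $H$, $U$ and $W$ as in Lemma \ref{descend}. The class of $(n_i)$ is a nontrivial element of $W$.

The loop $P/U$ is finitely generated and satisfies $x^{-1}\cdot xy=y$. By Theorems \ref{known}(iii) and \ref{BS} and Lemma \ref{nilinn}(ii), the group $M(P/U)$ is nilpotent. Let $G=\gen{\mu(x,y)\mid x,y\in X}\leq H$. By Lemma \ref{descend}, the kernel of $G\to M(P/U)$ commutes on $W$ with $G$. So $G$ induces a nilpotent group on $W$. Its generators are unipotent by Corollary \ref{engel}, and Lemma \ref{fixed} gives a nontrivial $w\in W$ fixed by $G$.

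Represent $w$ by a sequence $(w_i)$. Since $X$ is finite, all but finitely many $w_i$ are fixed by every $\mu(x,y)$ with $x,y\in X$. By Lemma \ref{closed}(i), these $w_i$ lie in $N_\mu(P)=1$. Hence $w=1$, a contradiction.
\end{proof}

Let $\Phi$ stand for either $N_\mu$ or $Z$. The \emph{upper $\Phi$-series} of $Q$ is defined by $\Phi_0=1$ and $\Phi_{i+1}/\Phi_i=\Phi(Q/\Phi_i)$.

\begin{lemma}
\label{length}
Let $Q$ be finitely generated. If $\Phi(\bar Q)\neq1$ for every nontrivial quotient $\bar Q$ of $Q$, then $\Phi_i=Q$ for some $i$.
\end{lemma}
\begin{proof}
Let $V=\bigcup_i\Phi_i$ and suppose that $nV\in\Phi(Q/V)$. Let $\alpha$ run through the finitely many inner mappings listed in Lemma \ref{closed}(i) or (ii). The elements $[n,\alpha]$ lie in $V$, and so in a single $\Phi_i$. By the same lemma, $n\in\Phi_{i+1}$. Thus $\Phi(Q/V)=1$, which forces $V=Q$. Some $\Phi_i$ then contains a finite generating set.
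\end{proof}

\begin{corollary}
\label{series}
The upper $N_\mu$-series of a finitely generated automorphic loop $Q$ reaches $Q$ in finitely many steps.
\end{corollary}

\section{Nilpotence modulo the middle nucleus}
\label{sec:main}
The factors in Corollary \ref{series} can be arbitrary groups. Inside the associator subloop we can do better.

\begin{proposition}
\label{assoc}
Let $Q$ be finitely generated. There are normal subloops
\[
1=V_0\leq V_1\leq\dots\leq V_r=A(Q)
\]
of $Q$ such that each $V_{j+1}/V_j$ is an abelian subgroup of $N_\mu(Q/V_j)$. In particular, $A(Q)$ is solvable.
\end{proposition}
\begin{proof}
We first show that in any automorphic loop $Q$, the group $A(Q)\cap N$ is nilpotent of class at most $2$, where $N=N_\mu(Q)$. Let $Y$ be the center of the group $N$; it is normal in $Q$. Let $n\in N$, $y\in Q$ and $\alpha=\lambda(n,y)$. Then $\alpha$ is trivial on $Q/N$, and also on $N$ by Lemma \ref{onN}(i). For $z\in Q$, write $z\alpha=zk$ with $k\in N$. By Lemma \ref{onN}(ii), on $N$ we have
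\[
T_zT_k=T_{zk}=\alpha^{-1}T_z\alpha=T_z .
\]
So $k\in Y$, and $\alpha$ is trivial on $Q/Y$. By Lemma \ref{closed}, $N/Y\leq\Nuc(Q/Y)$. Lemma \ref{onC}(ii) now shows that $x\mapsto T_x$ induces a homomorphism from $Q$ to the group $\Aut(N/Y)$. Its kernel contains $A(Q)$, so $(A(Q)\cap N)'\leq Y$, as required.

Now let $(N_i)$ be the finite series of Corollary \ref{series} and put $A_i=A(Q)\cap N_i$. In the loop $Q/A_i$, the subloop $A_{i+1}/A_i$ lies in both the associator subloop and the middle nucleus. So it is a group of class at most $2$. Inserting its derived subgroup, for each $i$, gives the desired series.
\end{proof}

\begin{proposition}
\label{variety}
A finitely generated automorphic loop that satisfies the identities
\begin{equation}
\label{laws}
[z,{}_3\,T_x]=1,\qquad [z,{}_4\,\lambda(x,y)]=1
\end{equation}
is centrally nilpotent.
\end{proposition}
\begin{proof}
Let $Q$ be such a loop. In a group, the first identity is the $3$-Engel law. So $Q/A(Q)$ is nilpotent by Heineken's theorem \cite{heineken}. We descend along the series of Proposition \ref{assoc}. It suffices to prove that $P$ is centrally nilpotent under the following hypotheses: $P=\gen{X}$ with $X$ finite, $P$ satisfies \eqref{laws}, and $P/V$ is centrally nilpotent for some abelian normal subloop $V\leq N_\mu(P)$.

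These hypotheses pass to quotients. By Lemma \ref{length}, we need only show that $Z(P)\neq1$ when $P\neq 1$. This is clear if $V=1$. Otherwise, $\Inn(P)$ induces a nilpotent group on $V$, by Lemmas \ref{nilinn}(i) and \ref{onN}(iii). The finitely many maps $T_x$ and $\lambda(x,y)$ with $x,y\in X$ are unipotent. By Lemma \ref{fixed}, they fix a common nontrivial element of $V$. This element is central by Lemma \ref{closed}(ii).
\end{proof}

\begin{theorem}[Bruck--Slaby Theorem for automorphic loops]
\label{main}
For every $d$ there is an integer $c(d)$ with the following property. If $Q$ is any automorphic loop, then every $d$-generated subloop of $Q/N_\mu(Q)$ is centrally nilpotent of class at most $c(d)$.
\end{theorem}
\begin{proof}
The automorphic loops that satisfy \eqref{laws} form a variety, which contains $Q/N_\mu(Q)$ by Corollary \ref{engel}. The free loop of rank $d$ in this variety is centrally nilpotent by Proposition \ref{variety}. Let $c(d)$ be its class.
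\end{proof}

\begin{corollary}
A finitely generated automorphic loop $Q$ with $Q=Q'$ is a group.
\end{corollary}
\begin{proof}
The loop $Q/N_\mu(Q)$ is centrally nilpotent and equal to its derived subloop, so it is trivial.
\end{proof}

For simple loops, finite generation is not needed. We follow Mal'cev's argument for locally nilpotent groups.

\begin{theorem}
\label{simple}
Every simple automorphic loop, finite or infinite, is a group.
\end{theorem}
\begin{proof}
Let $Q$ be simple and nonassociative. Then $N_\mu(Q)=1$, so all finitely generated subloops of $Q$ are centrally nilpotent by Theorem \ref{main}. Choose $n,x,y\in Q$ with $k=[n,\mu(x,y)]\neq1$. By simplicity, $n$ lies in the subloop generated by finitely many images of $k$ under inner mappings. Hence $n$ lies in the normal closure of $k$ in some finitely generated subloop $P$ containing $n$, $x$ and $y$. Let $Z_i$ be the first term of the upper central series of $P$ that contains $n$. Then $i\geq1$ and $k\in Z_{i-1}$. Since $Z_{i-1}$ is normal in $P$, it contains $n$, a contradiction.
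\end{proof}

\section{$\Gamma$-loops and the Burnside problem}
\label{sec:gamma}
We return to the setting of \cite{greer}, from which we need the following facts. A commutative automorphic loop $Q$ is a $\Gamma$-loop. In particular, the maps $P_x=L_xL_{x^{-1}}^{-1}$ satisfy
\begin{equation}
\label{P}
P_xP_yP_x=P_{yP_x},\qquad P_x^n=P_{x^n},\qquad JP_xJ=P_x^{-1},\qquad 1P_x=x^2 .
\end{equation}
Suppose also that $Q$ is uniquely $2$-divisible, that is, squaring is a bijection. Then $x\oplus y=(y^2P_x)^{1/2}$ makes $Q$ into a Bruck loop with the same powers, and
\begin{equation}
\label{greereq}
x\oplus z^{-1/2}=y^{-1}\oplus z^{1/2}
\end{equation}
holds for $z=xy$ \cite[Theorem 4.8 and Lemma 5.1]{greer}. Finally, in any Bruck loop of odd order, \eqref{greereq} has a solution $z$ for all $x$ and $y$. This is the consequence of the categorical isomorphism recorded after \cite[Theorem 5.2]{greer}.

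\begin{proposition}
\label{solvable}
The multiplication group of a finitely generated commutative automorphic loop is solvable.
\end{proposition}
\begin{proof}
Let $Q$ be such a loop and $N=N_\mu(Q)$. By Corollary \ref{series} and induction, it suffices to show that the kernel $F$ of $\Mlt(Q)\to\Mlt(Q/N)$ is metabelian. Let $g\in F$ and $x\in Q$, and write $xg=xk$ with $k\in N$. The inner mapping $\gamma=L_xgL_{xg}^{-1}$ is trivial on $Q/N$, and
\[
(xn)g=xk\cdot n\gamma=x(k\cdot n\gamma)\qquad\text{for all }n\in N.
\]
So $F$ acts on $xN$ as a group of affine maps of the abelian group $N$. The linear parts commute by Lemma \ref{onN}(iii). Hence $F''$ is trivial on every coset of $N$.
\end{proof}

\begin{remark}
Problem 7.2 of \cite{greer} asks whether the left multiplication group of $(Q,\oplus)$ is metabelian when $Q$ is commutative automorphic. That group is isomorphic to $\gen{P_x\mid x\in Q}$, so it is solvable when $Q$ is finitely generated. It need not be metabelian. For a commutative Moufang loop $Q$ of exponent $3$, it is $G=\Mlt(Q)$. If $G'$ is abelian, then each $\mu(x,y)\in G'$ fixes pointwise the $G'$-orbit of $1$. This orbit contains $Q'$, so $Q'\leq N_\mu(Q)=Z(Q)$. But such loops exist with arbitrarily large class \cite{smith}.
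\end{remark}

\begin{theorem}[Burnside Theorem]
\label{burnside}
Let $Q$ be a finitely generated commutative automorphic loop in which every element has finite odd order. Then $Q$ is finite.
\end{theorem}
\begin{proof}
Let $Q=\gen{X}$ with $X$ finite. Since $\gen{x^2}=\gen{x}$ for all $x$, the loop is uniquely $2$-divisible. Put $s_x=JP_x$. By \eqref{P}, $s_x^2=1$ and $s_xs_ys_x=s_{ys_x}$. Moreover, $s_xs_y=P_x^{-1}P_y$ is conjugate to $P_{x^{-1/2}}P_yP_{x^{-1/2}}$, which has the form $P_w$. So $s_xs_y$ has finite order.

The group $G=\gen{s_x\mid x\in X\cup\{1\}}$ lies in $\Mlt(Q)\gen{J}$, and so is solvable by Proposition \ref{solvable}. Suppose that $G$ is infinite. Take the last term of its derived series that has finite index, and factor out the next term and then the torsion of the resulting finitely generated abelian group. We obtain a quotient $\bar G$ with a nontrivial torsion-free abelian normal subgroup $B$ of finite index. If $s$ is the image of a generator and $b\in B$, then $s\cdot b^{-1}sb$ lies in $B$ and has finite order, so it is trivial. Thus $B$ is central, and $\bar G'$ is finite by Schur's theorem. But $\bar G$ is generated by finitely many elements of order at most $2$, so $\bar G/\bar G'$ is finite too. This contradiction shows that $G$ is finite.

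Let $O$ be the $G$-orbit of $1$. For $y\in O\cup X$ we have $s_y\in G$, so $P_y=s_1s_y\in G$. Then $O$ contains every $1P_y^n=y^{2n}$, and hence all of $\gen{y}$. Therefore $O$ contains $X$ and is a finite subloop of $(Q,\oplus)$. Its order is odd, because $J$ preserves $O$ and fixes only $1$.

Let $x,y\in O$ and choose $z\in O$ satisfying \eqref{greereq}. The same equation holds in $Q$ with $x\ld z$ in place of $y$. Cancelling in $(Q,\oplus)$ gives $y=x\ld z$, so $xy=z\in O$. Thus the finite set $O$ is a subloop of $(Q,\cdot)$ containing $X$, and $Q=O$.
\end{proof}

Applied to free loops, Theorem \ref{burnside} bounds the order of a $d$-generated commutative automorphic loop of odd exponent $n$ in terms of $d$ and $n$. In contrast, there are infinite $2$-generated automorphic loops of every prime exponent, and the example of exponent $2$ is commutative \cite{GRV}.

We finish with Problem 7.1 of \cite{greer}. A uniquely $2$-divisible group $G$ becomes a $\Gamma$-loop, and in particular a commutative loop, under
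\[
x\circ y=xy\,(y^{-1}x^{-1}yx)^{1/2}
\]
\cite[Theorem 2.5]{greer}. Greer and Raney \cite{GR} showed that this loop is automorphic when $G$ is split metabelian of odd order. An invariant ternary operation settles the general case.

\begin{theorem}
If $G$ is a uniquely $2$-divisible metabelian group, then $(G,\circ)$ is a commutative automorphic loop.
\end{theorem}
\begin{proof}
Let $B/G'$ be the subgroup of elements of $2$-power order in $G/G'$. Then $B$ is closed under square roots. By uniqueness of square roots, an element that commutes with $g^2$ commutes with $g$, so $B$ is abelian. Let
\[
D=\{(p,q)\in G\times G\mid pB=qB\}.
\]
This group is uniquely $2$-divisible, since $G/B$ is abelian and has no involutions. Define $\pi:D\to G$ by $(p,pa)\pi=pa^{1/2}$ for $a\in B$. For $a,b\in B$ we have $(a^qb)^{1/2}=(a^{1/2})^qb^{1/2}$, so $\pi$ is a homomorphism.

In any uniquely $2$-divisible group, put $t(x,e,y)=e\,(e^{-1}x\circ e^{-1}y)$. This operation is preserved by homomorphisms and by left multiplications. Using conjugations, we see that it is also preserved by right multiplications. Hence for $g\in G$, the map
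\[
z\mapsto(gz,zg)\pi=g\circ z
\]
preserves $t$. So all of $\Mlt(G,\circ)$ preserves $t$, and the inner mappings preserve $t(x,1,y)=x\circ y$.
\end{proof}

\section{Conclusion}
\label{sec:end}
The compactness argument in Theorem \ref{nontrivial} leaves the size of $c(d)$ undetermined. The bound in Theorem \ref{BS} is attained \cite{smith}, so $c(d)\geq d-2$.

\begin{problem}
Let $Q$ be an automorphic loop generated by $d\geq3$ elements. Is the class of $Q/N_\mu(Q)$ at most $d-2$?
\end{problem}

By Theorem \ref{threegen}, the next question has a positive answer for loops with three generators. A positive answer in general would make every automorphic loop an extension of a group by a $\Gamma$-loop.

\begin{problem}
Is $Q/N_\mu(Q)$ commutative for every automorphic loop $Q$?
\end{problem}

By Theorem \ref{main}, a finitely generated commutative automorphic loop is an extension of an abelian group by a centrally nilpotent loop. Finitely generated groups of this kind are residually finite by a theorem of P.~Hall.

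\begin{problem}
Is every finitely generated commutative automorphic loop residually finite?
\end{problem}

\end{document}
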